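\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\nn}[1]{[\![#1]\!]}
\numberwithin{equation}{section}

\title{The Generator Gradient without Smoothness:\\ A Dichotomy for Stochastic Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

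\begin{document}
\maketitle

\begin{abstract}
Gradient methods for stochastic differential equations (SDEs) are justified by spatial regularity of the coefficients, a property that learned models and feedback policies do not control. We determine when uniform ellipticity can replace it. Let the diffusion matrix range over an affine space $V$ of symmetric matrices. If the positive semidefinite part of $V$ is an ellipsoid or a paraboloid, then every uniformly elliptic model with bounded measurable coefficients has a unique law, its value is differentiable in the parameter, and the generator gradient formula holds with a bound that involves no spatial regularity. For every other $V$, each of these conclusions fails. Weak solutions can be non-unique, and every continuous function with values in a fixed interval is the value of a uniquely solvable model whose coefficients have arbitrarily small parameter gradient. In particular, weak uniqueness fails for uniformly elliptic time-dependent SDEs in the plane, the case between the classical uniqueness theorems and Nadirashvili's three-dimensional counterexample. Three volatility regimes suffice for this failure, while two never do, in any dimension.
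\end{abstract}

\section{Introduction}

We study diffusions in $\R^d$ on the time interval $[0,1]$ that depend on a parameter $\theta\in\R^n$ and solve
\begin{equation}\label{eq:sde}
dX_\theta(t)=\mu_\theta(t,X_\theta(t))\,dt+\sigma_\theta(t,X_\theta(t))\,dB(t).
\end{equation}
The diffusion matrix is $a_\theta=\frac12\sigma_\theta\sigma_\theta^\top$. The generator is $\cL_\theta=a_\theta:\nabla^2+\mu_\theta\cdot\nabla$, where $A:A'=\tr(AA')$. Given a reward rate $\rho_\theta$ and a terminal reward $g$, the quantity to be optimized is
\begin{equation}\label{eq:value}
v_\theta(t,x)=E\Big[\int_t^1\rho_\theta(s,X_\theta(s))\,ds+g(X_\theta(1))\;\Big|\;X_\theta(t)=x\Big].
\end{equation}
Wang, Blanchet and Glynn \cite{WBG} built a gradient estimator, with a running time that hardly depends on $n$, on the \emph{generator gradient formula}
\begin{equation}\label{eq:gg}
\nabla_\theta v_0(0,x)=E\int_0^1\big(\nabla_\theta a_0:\nabla^2v_0+\nabla_\theta\mu_0\cdot\nabla v_0+\nabla_\theta\rho_0\big)(t,X_0(t))\,dt .
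\end{equation}
Their analysis needs coefficients with two bounded space derivatives. They name this as the limitation of their theory, and they give numerical evidence that the method reaches further.

The restriction matters in the applications that motivate \eqref{eq:gg}. Optimal feedback policies are often discontinuous. A neural network can easily be made to output bounded, uniformly elliptic matrices, but this puts no bound on its space derivatives. For a parameter in the drift, Girsanov's theorem bounds the sensitivity however rough the drift is. For a parameter in the volatility there is no such change of measure. Yet \eqref{eq:gg} contains no space derivative of any coefficient. This suggests the following question.
\begin{center}
\textit{When does uniform ellipticity alone guarantee that the gradient exists,\\ is bounded, and is given by the generator gradient formula?}
\end{center}

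We give a necessary and sufficient condition. Suppose that $a_\theta(t,x)$ lies in an affine space $V$ of symmetric matrices. This space records which entries the model is allowed to change. Call $V$ \emph{round} if its positive semidefinite part $S$ is a solid ellipsoid or a solid elliptic paraboloid.

If $V$ is round, no spatial regularity is needed (Theorem~\ref{thm:pos}). If $V$ is not round, a uniformly elliptic diffusion matrix need not determine the law of the process (Theorem~\ref{thm:nonunique}). Even when the SDE has a unique strong solution and $a_\theta$ is smooth and almost constant in $\theta$, the value can be a prescribed continuous function of $\theta$, for instance a nowhere differentiable one (Theorem~\ref{thm:response}). Table~\ref{tab:classes} lists some common classes.

\begin{table}[tb]
\centering
\caption{Classes of diffusion matrices, with coefficients depending on time and state.}\label{tab:classes}
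\vspace{2mm}
\begin{tabular}{lllc}
\toprule
Class $V$ & Dimension & Shape of $S$ & Round\\
\midrule
Multiples of the identity & any $d$ & half-line & yes\\
Line through two regimes & any $d$ & segment or half-line & yes\\
First row and column free, the rest fixed & any $d$ & paraboloid & yes\\
Trace one & $d=2$ & disc & yes\\
\midrule
Diagonal & $d\ge2$ & orthant & no\\
Unrestricted & $d\ge2$ & semidefinite cone & no\\
Diagonal with trace one & $d\ge3$ & simplex & no\\
Unit diagonal (local correlation) & $d\ge3$ & elliptope & no\\
\bottomrule
\end{tabular}
\end{table}

The dichotomy also bears on a much older question. For bounded, measurable, uniformly elliptic coefficients, weak uniqueness holds when $d=1$, and when $d=2$ and the coefficients do not depend on time \cite{Kry69,SV}. It can fail when $d\ge3$ \cite{Nad}. To our knowledge the remaining case, $d=2$ with time-dependent coefficients, had not been decided. Corollary~\ref{cor:plane} shows that uniqueness fails there.

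\subsection{Literature Review}

\textbf{Gradient Estimation: }Likelihood ratio estimators for drift parameters are developed in \cite{YK}. Representations of the form \eqref{eq:gg} for smooth coefficients appear in \cite{GM,WBG}. We take from \cite{WBG} the idea of starting from an exact expression for $v_\theta-v_0$. Degenerate SDEs with smooth coefficients can have very irregular value functions \cite{HHJ}; the examples here are uniformly elliptic. Optimization over the volatility is an active subject. See \cite{ACLLS} for policy gradients, \cite{YDT} for convergence rates under a smallness condition, and \cite{Miao} for policy iteration without regularity of the policies.

\textbf{Equations with Measurable Coefficients: }Weak uniqueness is known for continuous diffusion matrices \cite{SV}, for matrices that are constant on finitely many polyhedra \cite{BP}, and for other special sets of discontinuities \cite{Kry04}. Sobolev estimates are known when the coefficients are rough in only a few variables \cite{KK,DK}. The Cordes condition \cite{Cor,MPS} restricts the values of $a$ instead. Our positive result combines a variant of the Cordes perturbation argument with the Krylov--Safonov estimates \cite{KS}. Both tools are classical. The main new point is that, among affine classes, this argument covers every case in which the conclusion is true.

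\textbf{Non-uniqueness and Laminates: }Nadirashvili \cite{Nad} found the first uniformly elliptic example of non-uniqueness, and Safonov \cite{Saf} developed it further. The idea of producing non-uniqueness by oscillations on infinitely many scales comes from these works. Iterated layering, or lamination, is a standard source of counterexamples for elliptic equations; see \cite{AFS}. We measure sensitivity in Hilbert's projective metric \cite{Bir}. Our Lemma~\ref{lem:gain} characterizes ellipsoids by a convexity property of this metric. It is similar in spirit to the curvature characterization in \cite{KeS}, which we do not use.

\subsection{Remarks on Paper Organization}
Section~\ref{sec:insights} explains the two mechanisms informally. Section~\ref{sec:main} states the theorems, and Section~\ref{sec:examples} applies them to planar and time-homogeneous models. Appendix~\ref{app:classical} lists the classical results that we use. The theorems are proved in Appendices~\ref{app:pos}--\ref{app:neg}.

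\section{Key Methodological Insights}\label{sec:insights}

This section is heuristic, and the proofs do not rely on it.

Applying It\^o's formula to $v_0$ along $X_\theta$ gives
\begin{equation}\label{eq:diff}
v_\theta(0,x)-v_0(0,x)=E\int_0^1\big[(\cL_\theta-\cL_0)v_0+\rho_\theta-\rho_0\big](t,X_\theta(t))\,dt .
\end{equation}
The issue is therefore whether $\nabla^2v_0$ is integrable against the occupation density. Suppose that $a=\hat a+\sum_i\gamma_i(t,x)D_i$ with $|\gamma|\le\tau<1$, and that the larger ellipsoid $|\gamma|\le1$ consists of semidefinite matrices. This last property says exactly that $\sum_i(\xi^\top D_i\xi)^2\le(\xi^\top\hat a\xi)^2$ for all $\xi$. By Plancherel's theorem, $a:\nabla^2$ is then an $L^2$ perturbation of $\hat a:\nabla^2$ of relative size $\tau$. So the Hessian and the occupation density are both in $L^2$, away from the starting time.

To see what can go wrong otherwise, let $d=2$ and write $(a_1,a_2)$ for a diagonal matrix. A coefficient that oscillates rapidly in $x_i$ acts like the constant matrix $\langle a/a_i\rangle/\langle1/a_i\rangle$, where the brackets denote averages over a period. A coefficient that oscillates rapidly in time acts like $\langle a\rangle$. Start from a medium $(1+s,1-s)$ with a small parameter $s$. Fix a small $\eta$ and $R\gg1/\eta$.
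\begin{enumerate}
\item Layer the medium in $x_2$ with $(\eta^2,\eta)$, in equal proportions. The result is close to $(\eta\frac{1+s}{1-s},\,2\eta)$.
\item Layer this in $x_1$ with $(R,1)$, in proportions $\eta/2$ and $1-\eta/2$. The result is close to $(2\frac{1+s}{1-s},\,2\eta)$.
\item Exchanging the axes in steps 1 and 2 gives $(2\eta,\,2\frac{1-s}{1+s})$. Alternate the two media in time. The result is close to $(1+2s,1-2s)$.
\end{enumerate}
We recover the original medium with twice the sensitivity, and we have added only materials that do not depend on $s$. The procedure can be nested $k$ times with the same materials, so the ellipticity constant does not deteriorate. A change of size $2^{-k}$ in the coefficient then changes the law by an amount of order one. In the limit, one coefficient has many laws.

For a general class $V$, we measure the sensitivity of a medium by its speed in Hilbert's metric. We show that layering with fixed materials converts any sensitive medium into any other, with an arbitrarily small loss of speed. A single layering that gains speed is then enough to close the loop. We show that such a layering exists unless $V$ is round.

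\section{Measurable Coefficients and the Generator Gradient}\label{sec:main}

A \emph{class} is an affine space $V$ of symmetric $d\times d$ matrices that contains a positive definite matrix. Put
\[
S=\{a\in V:a\succeq0\},\qquad S^\circ=\{a\in V:a\succ0\}.
\]
Then $S^\circ$ is the interior of $S$ in $V$. A $V$-valued coefficient is bounded and uniformly elliptic exactly when its values lie in a compact subset of $S^\circ$. We identify weak solutions with solutions of the martingale problem, and take $\sigma=\sqrt{2a}$.

\begin{definition}
A class $V$ of dimension $k$ is \emph{round} if, in suitable affine coordinates $\gamma\in\R^k$, the set $S$ is $\{|\gamma|\le1\}$ or $\{\gamma_k\ge\gamma_1^2+\dots+\gamma_{k-1}^2\}$.
\end{definition}

Since $S$ contains no line, every class of dimension at most one is round. The boundary of a round $S$ contains no segment, which accounts for the last four rows of Table~\ref{tab:classes}. The third row follows from the Schur complement formula.

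\subsection{Representation of the Gradient in Round Classes}

\begin{assumption}\label{ass}
The parameter ranges over an open neighbourhood of $0\in\R^n$. There are a compact set $K\subset S^\circ$ and constants $M,L$ for which the following hold.
\begin{enumerate}
\item For every $\theta$, the functions $a_\theta,\mu_\theta,\rho_\theta$ are Borel in $(t,x)$, with $a_\theta\in K$ and $|\mu_\theta|,|\rho_\theta|\le M$. The function $g$ is $C^2$, and $|g|,|\nabla g|,|\nabla^2g|\le M$.
\item For every $(t,x)$, the map $\theta\mapsto(a_\theta,\mu_\theta,\rho_\theta)(t,x)$ is $L$-Lipschitz and is differentiable at $0$.
\end{enumerate}
\end{assumption}

\begin{theorem}[Generator Gradient without Smoothness]\label{thm:pos}
Let $V$ be round and let Assumption~\ref{ass} hold.
\begin{enumerate}
\item For every $\theta$ and every starting point, \eqref{eq:sde} has a weak solution, unique in law. The generalized derivatives $\nabla v_\theta$ and $\nabla^2v_\theta$ are locally square integrable in $(t,x)$.
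\item For every $x$, the map $\theta\mapsto v_\theta(0,x)$ is $CL$-Lipschitz, where $C$ depends only on $V,K,M$. It is differentiable at $0$, and \eqref{eq:gg} holds with an absolutely integrable integrand.
\item If $a_\theta,\mu_\theta,\rho_\theta$ are mollified in $(t,x)$, the gradient of the mollified model at $\theta=0$ converges to $\nabla_\theta v_0(0,x)$ as the mollification radius tends to zero.
\end{enumerate}
\end{theorem}

\begin{remark}
The ellipticity ratio may be arbitrarily large, and $C$ does not depend on $n$. By part 3, an estimator that is unbiased for the mollified models is asymptotically unbiased for the original one.
\end{remark}

\subsection{Failure in All Other Classes}

In the next two theorems there is no drift and no reward rate, and the process starts at the origin.

\begin{theorem}[Non-uniqueness]\label{thm:nonunique}
Suppose that $V$ is not round. There are a compact convex set $K\subset S^\circ$ and matrices $a_*$ and $b\ne0$, with $a_*\pm b\in K$, that have the following property. For every $\eps>0$ there is a Borel function $a:[0,1]\times\R^d\to K$ with finitely many values such that, for \emph{every} $s\in[-1,1]$, the equation
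\[
dX(t)=\sqrt{2a(t,X(t))}\,dB(t),\qquad X(0)=0,
\]
has a weak solution whose law is within Prokhorov distance $\eps$ of the law of $\sqrt{2(a_*+sb)}\,B$. If $S$ is bounded, $a$ can be taken independent of $t$.
\end{theorem}

One might hope to recover the gradient by assuming that the model is well posed. The next theorem shows that this does not help.

\begin{theorem}[Arbitrary Dependence on the Parameter]\label{thm:response}
Suppose that $V$ is not round. There are a compact set $K\subset S^\circ$, a reward $g(x)=\cos(\xi\cdot x)$ and an interval $J$ of positive length that have the following property. For every compact $\Theta\subset\R^n$, every continuous $\phi:\Theta\to J$ and every $\eps>0$, there is a function $a:\R^n\times[0,1]\times\R^d\to K$ such that:
\begin{enumerate}
\item for every $T<1$, $a$ is $C^\infty$ with bounded derivatives on $\R^n\times[0,T]\times\R^d$, so that \eqref{eq:sde} has a unique strong solution on $[0,1]$;
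\item each derivative of $a$ in $\theta$ alone is bounded on the whole domain, and $|\nabla_\theta a_\theta(t,x)|\le\eps$;
\item $v_\theta(0,0)=\phi(\theta)$ for all $\theta\in\Theta$.
\end{enumerate}
If part 3 is weakened to $|v_\theta(0,0)-\phi(\theta)|\le\eps$, then part 1 can be achieved with $T=1$.
\end{theorem}

\begin{remark}
The models in the last sentence have all the smoothness required in \cite{WBG}. So the obstruction is already present for smooth models, whose gradients cannot be bounded in terms of the ellipticity constants, the reward and $\sup|\nabla_\theta a|$.
\end{remark}

\subsection{The Dichotomy}

\begin{corollary}\label{cor:dich}
For a class $V$, the following are equivalent.
\begin{enumerate}
\item $V$ is round.
\item Weak uniqueness holds for every driftless SDE whose diffusion matrix is Borel, bounded, uniformly elliptic and $V$-valued.
\item Under Assumption~\ref{ass}, whenever \eqref{eq:sde} is well posed for all $\theta$, the map $\theta\mapsto v_\theta(0,0)$ is differentiable at $0$.
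\item For every compact $K\subset S^\circ$ and $g\in C_b^2$ there is a constant $C$ such that $|\del_\theta v_\theta(0,0)|\le C\sup|\del_\theta a|$ for all $C_b^\infty$ families $a:\R\times[0,1]\times\R^d\to K$, with $\mu=0$ and $\rho=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem~\ref{thm:pos} shows that 1 implies the others. If 1 fails, Theorem~\ref{thm:nonunique} with small $\eps$ contradicts 2. Theorem~\ref{thm:response} with $\Theta=[-1,1]$ and a nowhere differentiable $\phi$ contradicts 3. Its last sentence, with a non-constant $\phi$ and $\eps\to0$, contradicts 4.
\end{proof}

\section{Examples: Planar and Time-Homogeneous Models}\label{sec:examples}

Consider first a feedback rule that switches between finitely many volatility regimes.

\begin{corollary}[Two Regimes and Three Regimes]\label{cor:plane}
In every dimension, a Borel coefficient $a(t,x)$ with two positive definite values determines a unique law. In the plane, there are $0<\eta<R$ and a Borel function
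\[
a:[0,1]\times\R^2\to\{\diag(\eta,\eta),\ \diag(R,\eta),\ \diag(\eta,R)\}
\]
for which $dX=\sqrt{2a(t,X)}\,dB$, $X(0)=0$, has weak solutions with different laws.
\end{corollary}

The first assertion is Theorem~\ref{thm:pos} for the line through the two values. The second is Theorem~\ref{thm:nonunique} for the diagonal class, together with a reduction to three values given in Appendix~\ref{app:three}.

The same theorems classify time-homogeneous equations.

\begin{corollary}[Time-Homogeneous Equations]\label{cor:hom}
Let $W$ be a linear space of symmetric matrices that contains a positive definite matrix. Weak uniqueness holds for all driftless SDEs with a Borel, bounded, uniformly elliptic coefficient $a:\R^d\to W$ if and only if $\{a\in W:a\succeq0,\ \tr\,a=1\}$ is a solid ellipsoid, possibly a point or a segment.
\end{corollary}

\begin{proof}
The class $V=\{a\in W:\tr\,a=1\}$ has bounded $S$. If $S$ is not an ellipsoid, apply Theorem~\ref{thm:nonunique}. If it is, Theorem~\ref{thm:pos} on successive unit intervals gives uniqueness for $a/\tr\,a$. A random time change puts the solutions for $a$ and for $a/\tr\,a$ in one-to-one correspondence \cite[Section 6.5]{SV}.
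\end{proof}

When $W$ consists of all symmetric matrices, this set is a disc for $d=2$ and is not an ellipsoid for $d\ge3$. The planar uniqueness theorem of \cite{Kry69} and the counterexample of \cite{Nad} are thus two cases of one criterion.

\section{Concluding Remarks}

Whether a uniformly elliptic model needs spatial regularity is decided by the shape of its set of admissible covariances. In a round class the gradient is controlled for any architecture and any policy. Examples are a scalar volatility, a mixture of two regimes, and one controlled coordinate correlated with any number of factors of fixed covariance. In any other class, some further restriction is necessary, such as a modulus of continuity or a smaller range of values.

The results have limits. We do not treat jumps or degenerate models such as the CIR process. The constant in Theorem~\ref{thm:pos} depends on $d$ through $V$, and we do not claim a finite variance estimator for measurable coefficients. The counterexamples come with no bound on how fast their space derivatives grow. Finally, the dichotomy concerns all compact subsets of $S^\circ$ at once. For a single compact set $K$, Appendix~\ref{app:pos} applies whenever $K$ lies in the relative interior of an ellipsoid of semidefinite matrices with positive definite centre. We do not know whether this condition is necessary.

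\begin{thebibliography}{99}\small
\bibitem{ACLLS} L. A. Abbas-Turki, J.-F. Chassagneux, J.-P. Lemor, G. Loeper and S. Sananes (2026). Stochastic policy gradient methods in the uncertain volatility model. arXiv:2605.06670.
\bibitem{AFS} K. Astala, D. Faraco and L. Sz\'ekelyhidi (2008). Convex integration and the $L^p$ theory of elliptic equations. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 7, 1--50.
\bibitem{BP} R. F. Bass and \'E. Pardoux (1987). Uniqueness for diffusions with piecewise constant coefficients. \emph{Probab. Theory Related Fields} 76, 557--572.
\bibitem{Bir} G. Birkhoff (1957). Extensions of Jentzsch's theorem. \emph{Trans. Amer. Math. Soc.} 85, 219--227.
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy (1998). \emph{Real Algebraic Geometry}. Springer.
\bibitem{Cor} H. O. Cordes (1956). \"Uber die erste Randwertaufgabe bei quasilinearen Differentialgleichungen zweiter Ordnung in mehr als zwei Variablen. \emph{Math. Ann.} 131, 278--312.
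\bibitem{DK} H. Dong and N. V. Krylov (2010). Second-order elliptic and parabolic equations with $B(\R^2,VMO)$ coefficients. \emph{Trans. Amer. Math. Soc.} 362, 6477--6494.
\bibitem{GM} E. Gobet and R. Munos (2005). Sensitivity analysis using It\^o--Malliavin calculus and martingales, and application to stochastic optimal control. \emph{SIAM J. Control Optim.} 43, 1676--1713.
\bibitem{HHJ} M. Hairer, M. Hutzenthaler and A. Jentzen (2015). Loss of regularity for Kolmogorov equations. \emph{Ann. Probab.} 43, 468--527.
\bibitem{KeS} P. Kelly and E. G. Straus (1958). Curvature in Hilbert geometries. \emph{Pacific J. Math.} 8, 119--125.
\bibitem{KK} D. Kim and N. V. Krylov (2007). Parabolic equations with measurable coefficients. \emph{Potential Anal.} 26, 345--361.
\bibitem{Kry69} N. V. Krylov (1969). On It\^o's stochastic integral equations. \emph{Theory Probab. Appl.} 14, 330--336.
\bibitem{Kry80} N. V. Krylov (1980). \emph{Controlled Diffusion Processes}. Springer.
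\bibitem{Kry87} N. V. Krylov (1987). \emph{Nonlinear Elliptic and Parabolic Equations of the Second Order}. Reidel.
\bibitem{Kry04} N. V. Krylov (2004). On weak uniqueness for some diffusions with discontinuous coefficients. \emph{Stochastic Process. Appl.} 113, 37--64.
\bibitem{KS} N. V. Krylov and M. V. Safonov (1981). A certain property of solutions of parabolic equations with measurable coefficients. \emph{Math. USSR Izv.} 16, 151--164.
\bibitem{Lie} G. M. Lieberman (1996). \emph{Second Order Parabolic Differential Equations}. World Scientific.
\bibitem{MPS} A. Maugeri, D. K. Palagachev and L. G. Softova (2000). \emph{Elliptic and Parabolic Equations with Discontinuous Coefficients}. Wiley-VCH.
\bibitem{Miao} L. Miao (2026). Global Sobolev convergence of Howard iteration for finite-horizon controlled diffusions. arXiv:2609.15607.
\bibitem{Nad} N. Nadirashvili (1997). Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 24, 537--549.
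\bibitem{Saf} M. V. Safonov (1999). Nonuniqueness for second-order elliptic equations with measurable coefficients. \emph{SIAM J. Math. Anal.} 30, 879--895.
\bibitem{SV} D. W. Stroock and S. R. S. Varadhan (1979). \emph{Multidimensional Diffusion Processes}. Springer.
\bibitem{WBG} S. Wang, J. Blanchet and P. Glynn (2024). An efficient high-dimensional gradient estimator for stochastic differential equations. arXiv:2407.10065.
\bibitem{YK} J. Yang and H. J. Kushner (1991). A Monte Carlo method for sensitivity analysis and parametric optimization of nonlinear stochastic systems. \emph{SIAM J. Control Optim.} 29, 1216--1249.
\bibitem{YDT} W. Yu, Q. Du and W. Tang (2026). A proximal gradient algorithm for entropy-regularized stochastic control: a convergence rate analysis. arXiv:2612.14350.
\end{thebibliography}

\appendix

\section{Classical Results Used in the Proofs}\label{app:classical}

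Let $\cL=a:\nabla^2+\mu\cdot\nabla$ have bounded Borel coefficients, with $a$ uniformly elliptic. The constants below depend only on $d$ and on these bounds. We write $B_r$ for the closed ball of radius $r$ about the origin.

\begin{description}
\item[(F1)] \cite[Chapter 2]{Kry80}. A weak solution exists from every starting point. Every weak solution satisfies Krylov's estimate $E\int_0^1|f(t,X(t))|\,dt\le C\|f\|_{L^{d+1}}$. It\^o's formula holds for bounded continuous $F$ whose generalized derivatives $\del_tF,\nabla F,\nabla^2F$ are bounded.

\item[(F2)] \cite{KS}, \cite[Chapter VII]{Lie}. There is $\alpha\in(0,1)$ such that, if $u\in C^{1,2}([0,1]\times B_1)$ and $\del_tu+\cL u=-f$, then the supremum and the parabolic $\alpha$-H\"older seminorm of $u$ on $[0,\frac12]\times B_{1/2}$ are at most $C(\|u\|_{L^2([0,1]\times B_1)}+\|f\|_\infty)$.

\item[(F3)] (Evans--Krylov; \cite[Chapter 6]{Kry87}.) Let $\cE$ be a compact set of positive definite matrices, $M\ge0$ and $f\in C_c^\infty((0,T)\times\R^d)$. The equation
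\[
\del_tu+\max_{a\in\cE}a:\nabla^2u+M|\nabla u|=-f,\qquad u(T,\cdot)=0,
\]
has a solution in $C_b^{1,2}([0,T]\times\R^d)$.

\item[(F4)] \cite[Section 6.2]{SV}. If, for every starting time and point, all weak solutions have the same one-dimensional marginals, then weak uniqueness holds.
\end{description}

\section{Proof of Theorem \ref{thm:pos}}\label{app:pos}

The interiors of the ellipsoids $\{\gamma_k\ge\gamma_1^2+\dots+\gamma_{k-1}^2+\delta\gamma_k^2\}$ increase to the interior of the paraboloid as $\delta\downarrow0$. So in both round cases there are $\hat a\succ0$, symmetric matrices $D_i$ and $\tau<1$ such that the sets $\cE_r=\{\hat a+\sum_i\gamma_iD_i:|\gamma|\le r\}$ satisfy
\[
K\subset\cE_\tau,\qquad\cE_1\subset S .
\]
Call $\cL$ \emph{admissible} if its coefficients are Borel, $a\in\cE_\tau$ and $|\mu|\le M$. Then $a\succeq(1-\tau)\hat a$. Admissibility is preserved by mollification and by the rescaling $(t,y)\mapsto(r^2t,x+ry)$ with $r\le1$. Outside the time interval $[0,1]$ we set $a=\hat a$, and we set drifts and source terms to zero. Constants $C$ depend only on $V,K,M$.

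Let $\omega(y)=\exp(-\sqrt{1+|y|^2})$. Fix the starting point $(0,x)$, and for $r\le\frac12$ define
\[
\|\psi\|_{(r)}^2=\int_0^4\!\!\int_{\R^d}\omega(y)^2|\psi(r^2t,x+ry)|^2\,dy\,dt,\qquad
\nn\psi=\sum_{i\ge1}4^{-i}\|\psi\|_{(2^{-i})} .
\]
Each $\|\cdot\|_{(r)}$ is at most an $r$-dependent multiple of $\|\cdot\|_{(1/2)}$. The dominated convergence theorem holds for the norm $\nn\cdot$, and $\nn1<\infty$. All estimates below are uniform in the starting point, and hold equally for other starting times.

\subsection{Three Estimates}

\begin{lemma}\label{lem:L2}
Let $\cL$ be admissible and $T\le8$. If $\omega u\in W^{1,2}_2((0,T)\times\R^d)$ and $u(T,\cdot)=0$, then
\[
\big\|\omega\,(|u|+|\nabla u|+|\nabla^2u|+|\del_tu|)\big\|_{L^2}\le C\|\omega(\del_t+\cL)u\|_{L^2}.
\]
\end{lemma}

\begin{proof}
For $\beta\ge1$ put $U=e^{\beta t}\omega u$ and $h=(\del_t+\hat a:\nabla^2-\beta)U$. Extend $h$ by zero to all times. The function with Fourier transform $\widehat h(\eta,\xi)/(i\eta-\xi^\top\hat a\xi-\beta)$ vanishes for $t\ge T$, so it agrees with $U$ on $(0,T)$. Since $\cE_1$ consists of semidefinite matrices, $\sum_i(\xi^\top D_i\xi)^2\le(\xi^\top\hat a\xi)^2$. The Cauchy--Schwarz inequality and Plancherel's theorem give
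\[
\|(a-\hat a):\nabla^2U\|_{L^2}\le\tau\Big(\sum_i\|D_i:\nabla^2U\|_{L^2}^2\Big)^{1/2}\le\tau\|h\|_{L^2}.
\]
Likewise $\|U\|_{L^2}+\|\nabla U\|_{L^2}\le C\beta^{-1/2}\|h\|_{L^2}$ and $\|\nabla^2U\|_{L^2}+\|\del_tU\|_{L^2}\le C\|h\|_{L^2}$. The first two derivatives of $\log\omega$ are bounded, so
\[
e^{\beta t}\omega(\del_t+\cL)u=h+(a-\hat a):\nabla^2U+O(|U|+|\nabla U|),
\]
with an implied constant independent of $\beta$. For a large fixed $\beta$, the right side has norm at least $\frac{1-\tau}2\|h\|_{L^2}$.
\end{proof}

\begin{lemma}\label{lem:sol}
Let $\cL$ be admissible and let $f$ be bounded and Borel on $[0,1]\times\R^d$. There is a bounded, H\"older continuous $u$, vanishing for $t\ge1$, such that $\del_tu+\cL u=-f$ almost everywhere and
\begin{equation}\label{eq:morrey}
r^2\big\||\nabla u|+|\nabla^2u|+|\del_tu|\big\|_{(r)}\le Cr^\alpha\|f\|_\infty,\qquad r\le\tfrac12 .
\end{equation}
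In particular $\nn{\,|\nabla u|+|\nabla^2u|+|\del_tu|\,}\le C\|f\|_\infty$.
\end{lemma}

\begin{proof}
Suppose first that the coefficients and $f$ are $C_b^\infty$, with $f=0$ for $t\ge1$. The classical solution satisfies $|u|\le\|f\|_\infty$. By (F2),
\[
|u(t,y)-u(t',y')|\le C\|f\|_\infty(|t-t'|^{1/2}+|y-y'|)^\alpha .
\]
Take a smooth $\zeta$ with $\zeta=1$ on $[0,4]$ and $\zeta(8)=0$. Apply Lemma~\ref{lem:L2}, for the rescaled operator, to $\zeta(t)[u(r^2t,x+ry)-u(0,x)]$. The right side is at most $C(r^\alpha+r^2)\|f\|_\infty$, which gives \eqref{eq:morrey}.

In general, approximate the coefficients and $f$ almost everywhere by smooth ones with the same bounds. Along a subsequence the solutions converge locally uniformly, and their derivatives converge weakly in $L^2_{\rm loc}$. The equation and the estimates pass to the limit.
\end{proof}

\begin{lemma}\label{lem:occ}
Every weak solution $X$ for an admissible operator, started at $(0,x)$, satisfies
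\[
E\int_{r^2}^{4r^2}|\psi(t,X(t))|\,dt\le Cr^2\|\psi\|_{(r)}\quad(r\le\tfrac12),\qquad E\int_0^1|\psi(t,X(t))|\,dt\le C\nn\psi .
\]
\end{lemma}

\begin{proof}
After rescaling, the first claim reads $E\int_1^4|\psi|\,dt\le C\|\omega\psi\|_{L^2}$ for a process started at the origin. It suffices to prove this for $0\le\psi\in C_c^\infty((1,4)\times\R^d)$, since it then follows that the occupation measure has a density in $L^2(\omega^{-2})$ there.

Let $u$ be given by (F3) with $\cE=\cE_\tau$, $T=4$ and $f=\psi$. It\^o's formula gives $E\int\psi\,dt\le u(0,0)$. A measurable choice of maximizers yields an admissible $\cL'$ with $\del_tu+\cL'u=-\psi$. As $\psi=0$ for $t\le1$, (F2) and Lemma~\ref{lem:L2} give
\[
u(0,0)\le C\|\omega u\|_{L^2}\le C\|\omega\psi\|_{L^2}.
\]
The second claim follows by summing over $r=2^{-i}$.
\end{proof}

\subsection{Completion of the Proof}

Let $\cL,f,u$ be as in Lemma~\ref{lem:sol}, and let $X'$ be any weak solution from $(0,x)$ for any admissible $\cL'$. Mollifications of $u$ converge uniformly, and their derivatives converge in $\|\cdot\|_{(1/2)}$. Apply It\^o's formula to them on $[\delta,1]$. By Lemma~\ref{lem:occ} we may remove the mollification and then let $\delta\to0$. This gives
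\begin{equation}\label{eq:ito}
E\int_0^1f(t,X'(t))\,dt-u(0,x)=E\int_0^1(\cL'-\cL)u(t,X'(t))\,dt .
\end{equation}

\textbf{Uniqueness and the Lipschitz bound.} With $\cL'=\cL$, \eqref{eq:ito} determines $E\int f(t,X(t))\,dt$ for all bounded $f$. By path continuity it determines the marginals. So (F1) and (F4) give existence and uniqueness. Moreover $v_\theta-g$ is the function $u$ of Lemma~\ref{lem:sol} for $\cL_\theta$ and $f=\rho_\theta+\cL_\theta g$. This proves part 1.

Now \eqref{eq:ito} and It\^o's formula for $g$ yield \eqref{eq:diff}, and the same identity holds for any two parameter values. Lemmas~\ref{lem:sol} and~\ref{lem:occ} then give $|v_\theta(0,x)-v_{\theta'}(0,x)|\le CL|\theta-\theta'|$.

\textbf{Stability.} Suppose that the coefficients of admissible operators $\cL^j$ converge almost everywhere to those of $\cL$. Let $X^j$ and $X$ be the corresponding solutions. We claim that, if $\nn\psi<\infty$ and $\nn{\psi^j-\psi}\to0$, then
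\begin{equation}\label{eq:stab}
E\int_0^1\psi^j(t,X^j(t))\,dt\to E\int_0^1\psi(t,X(t))\,dt .
\end{equation}
By Lemma~\ref{lem:occ} and truncation, we may assume that $\psi^j=\psi$ is bounded. By \eqref{eq:ito} with $f=\psi$, the two sides then differ by at most $C\nn{(\cL^j-\cL)u}$. This tends to zero by dominated convergence.

\textbf{Differentiability.} Let $\theta_j\to0$ with $\theta_j/|\theta_j|\to e$. The functions
\[
\psi^j=|\theta_j|^{-1}\big[(\cL_{\theta_j}-\cL_0)v_0+\rho_{\theta_j}-\rho_0\big]
\]
converge almost everywhere to the inner product of $e$ with the integrand of \eqref{eq:gg}. They are dominated by $CL(1+|\nabla v_0|+|\nabla^2v_0|)$, so they converge in $\nn\cdot$. By \eqref{eq:diff} and \eqref{eq:stab}, $(v_{\theta_j}-v_0)(0,x)/|\theta_j|$ tends to the inner product of $e$ with the right side of \eqref{eq:gg}. Every nonzero sequence tending to $0$ has a subsequence of this kind. This proves part 2.

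\textbf{Mollification.} The mollified operators $\cL^j_\theta$ are admissible, and the mollified data satisfy part 2 of Assumption~\ref{ass}. Hence \eqref{eq:gg} holds for their values $v^j_\theta$. The data and their $\theta$-gradients at $0$ converge boundedly and almost everywhere. Also,
\[
(\del_t+\cL_0^j)(v_0^j-v_0)=-(\cL^j_0-\cL_0)v_0-(\rho_0^j-\rho_0)\to0\quad\text{in }\|\cdot\|_{(1/2)}.
\]
By Lemma~\ref{lem:L2}, $\nabla v_0^j$ and $\nabla^2v_0^j$ converge in $\|\cdot\|_{(1/2)}$. By the uniform bound \eqref{eq:morrey}, they converge in $\nn\cdot$. So the integrands in \eqref{eq:gg} converge in $\nn\cdot$, and \eqref{eq:stab} proves part 3. \qed

\section{An Amplifier in Every Class That Is Not Round}\label{app:amp}

This appendix is finite-dimensional, and the letters $x,y$ denote points of a cone. Assume that $V$ is not round. Let $\mathbb V$ be the linear span of $\{(1,a):a\in V\}$, so that $\dim\mathbb V\ge3$. The cone
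\[
\cC=\{(m,Q)\in\mathbb V:m\ge0,\ Q\succeq0\}
\]
is closed and convex and contains no line. Its interior in $\mathbb V$ is $\cC^\circ=\{m>0,\ Q\succ0\}$, and $\pi(m,Q)=Q/m$ maps $\cC^\circ$ onto $S^\circ$.

A \emph{wave} is one of the linear functionals $\ell_\xi(m,Q)=\xi^\top Q\xi$ with $\xi\ne0$ or, if $S$ is unbounded, the functional $\ell_0(m,Q)=m$. These will correspond to layering in space and in time. Waves are positive on $\cC^\circ$. Every point of $\del\cC$ is annihilated by some wave: either $Q$ is singular, or $m=0$ and $Q\succ0$, in which case $S$ is unbounded.

A \emph{state} is a pair $Z=(q,w)\in\cC^\circ\times\mathbb V$. It represents the curve of matrices $s\mapsto\pi(q+sw)$. Its \emph{speed} is
\[
N(Z)=c_+-c_-,\qquad c_-=\max\{c:w-cq\in\cC\},\quad c_+=\min\{c:cq-w\in\cC\}.
\]
If a nonzero linear functional $f$ is nonnegative on $\cC$, then $c_-\le f(w)/f(q)\le c_+$. The state is \emph{inert} if $N(Z)=0$, that is, if $w$ is a multiple of $q$.

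A \emph{split} is a decomposition $Z=Z'+Z''$ into two states such that, for some wave $\ell$,
\begin{equation}\label{eq:split}
\frac{\ell(w')}{\ell(q')}=\frac{\ell(w'')}{\ell(q'')} .
\end{equation}
The maps $(q,w)\mapsto\kappa(q,\lambda w+cq)$, with $\kappa>0$ and $\lambda,c\in\R$, send splits to splits.

\begin{proposition}\label{prop:amp}
There are a state $Z_*=(q_*,w_*)$ with $N(Z_*)>0$ and a finite binary tree of splits with root $Z_*$ such that at least one leaf is inert, and every leaf that is not inert has the form
\[
\kappa(q_*,\lambda w_*+cq_*),\qquad\kappa>0,\quad|\lambda|<1 .
\]
\end{proposition}

We prove this after two lemmas.

\subsection{Converting One State into Another}

\begin{lemma}\label{lem:transfer}
Let $Z$ and $Z_*$ be states that are not inert, and let $\eps>0$. A finite sequence of splits, each of which removes an inert state, leads from $Z$ to a state $\kappa(q_*,\lambda w_*+cq_*)$ with $|\lambda|\le(1+\eps)N(Z)/N(Z_*)$.
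\end{lemma}

\begin{proof}
For $x,y\in\del\cC\setminus\{0\}$, write $x\sim y$ if $x+y\in\cC^\circ$. This relation is open, and is unchanged when $x$ or $y$ is multiplied by a positive number. Every $x$ has a neighbour, namely $q-tx$ with $q\in\cC^\circ$ and $t$ maximal subject to $q-tx\in\cC$. All boundary points near $x$ share that neighbour, so the components of the graph $\sim$ are open. Since $\dim\mathbb V\ge3$, the set $\del\cC\setminus\{0\}$ is connected. Hence the graph is connected.

For $x\sim y$, let $[x,y;\nu]$ denote any state with $q=x+y$ and $w=\nu x+cq$ for some $c$. Such a state is also of the form $[y,x;-\nu]$. A state of speed $N>0$ has the form $[x,y;N]$, with $x=(w-c_-q)/N$ and $y=(c_+q-w)/N$.

Consider a state $[x,y;\nu]$, a point $y'\sim x$ and $\eta\in(0,1)$. Put $\tilde q=(1-\eta)x+\kappa y'\in\cC^\circ$. Then $q-\tilde q=\eta x+y-\kappa y'$ lies in $\cC^\circ$ for small $\kappa>0$. If $y'=y$, it does so for all $\kappa\in(0,1)$. The decomposition
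\[
(q,w)=(\tilde q,\ \nu x+c\tilde q)+(q-\tilde q,\ c(q-\tilde q))
\]
satisfies \eqref{eq:split} for any wave with $\ell(x)=0$, and its second term is inert. We have obtained the move
\begin{equation}\label{eq:move}
[x,y;\nu]\longrightarrow\Big[(1-\eta)x,\ \kappa y';\ \frac{\nu}{1-\eta}\Big].
\end{equation}

Write $Z=[x,y;N(Z)]$ and $Z_*=[x_*,y_*;N(Z_*)]$. Choose a walk $x=x_0\sim x_1\sim\dots\sim x_r$ whose last two points are $x_*,y_*$. In the $i$th move, keep the direction $x_{i-1}$ and replace the other direction by $x_i$. After $r$ moves the state is $[\kappa_1x_*,\kappa_2y_*;\nu]$ with $|\nu|=(1-\eta)^{-r}N(Z)$.

One more move makes the two coefficients equal. If $\kappa_1\le\kappa_2$, use \eqref{eq:move} with $y'=y$ and $\kappa=(1-\eta)\kappa_1/\kappa_2$; the other case is symmetric. The final state has the required form, with $|\lambda|=(1-\eta)^{-r-1}N(Z)/N(Z_*)$. As $r$ does not depend on $\eta$, a small $\eta$ gives the claim.
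\end{proof}

\subsection{A Split That Gains Speed}

\begin{lemma}\label{lem:gain}
There is a split $Z=Z'+Z''$ with $N(Z)>\max\{N(Z'),N(Z'')\}$.
\end{lemma}

\begin{proof}
Suppose that there is none. We show that $V$ is round.

\textbf{Step 1: an inequality.} Let $\ell$ be a wave that is positive at $x,\tilde x,y\in\cC$. Let $f,h$ be linear functionals, nonnegative on $\cC$, with $f(y)=h(x)=0$ and $f(x),f(\tilde x),h(y)>0$. We claim that
\begin{equation}\label{eq:ptolemy}
(\sqrt F-1)^2\le H,\qquad\text{where}\quad F=\frac{f(\tilde x)\ell(x)}{f(x)\ell(\tilde x)},\quad H=\frac{h(\tilde x)\ell(y)}{h(y)\ell(\tilde x)} .
\end{equation}
By scaling, assume that $\ell=1$ at the three points and that $f(x)=h(y)=1$. Then $F=f(\tilde x)$ and $H=h(\tilde x)$. For $p\in\{x,\tilde x\}$ and $\delta\in(0,1)$ define the pair
\[
Z_\delta(p)=\big(\delta p+(1-\delta)y,\ \delta(1-\delta)(p-y)\big).
\]
Its components satisfy $\ell(w)=0$, $w+\delta q=\delta p$ and $(1-\delta)q-w=(1-\delta)y$. So adding any element of $\cC^\circ$ to its first component gives a state of speed at most one.

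Fix $t,\kappa>0$, and for small $\delta$ let $(q,w)=Z_\delta(x)+tZ_{\kappa\delta}(\tilde x)$. After the perturbation just described this sum is a split, so it has speed at most one. Letting the perturbation tend to zero, we obtain
\[
1\ge\frac{f(w)}{f(q)}-\frac{h(w)}{h(q)}
=1-\delta\,\frac{1+t\kappa^2F}{1+t\kappa F}+\delta\,\frac{1+t\kappa(1-H)}{1+t}+O(\delta^2).
\]
Therefore
\[
\frac{1+t\kappa(1-H)}{1+t}\le\frac{1+t\kappa^2F}{1+t\kappa F}\qquad\text{for all }t>0 .
\]
The two sides agree at $t=0$. Comparing their derivatives there gives $\kappa(1-H+F)\le1+\kappa^2F$. The choice $\kappa=F^{-1/2}$ yields \eqref{eq:ptolemy}.

\textbf{Step 2: coordinates.} The set $\del\cC$ is semialgebraic, so it is a finite union of analytic manifolds \cite[Section 2.9]{BCR}. Hence it is an analytic hypersurface near some point $x\ne0$. Let $h$ be a supporting functional at $x$. Complete it to linear coordinates $(h,u,z)$, with $u\in\R^{\dim\mathbb V-2}$ and $x=(0,0,1)$. Near $x$, the section $\cC\cap\{z=1\}$ is $\{h\ge\Gamma(u)\}$, where
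\[
\Gamma(u)=P_2(u)+P_3(u)+O(|u|^4),
\]
$P_2\ge0$ is a quadratic form, and $P_3$ is a cubic form.

For fixed $u$ and large $z$ we have $1/z\ge\Gamma(u/z)$, so $(1,u,z)\in\cC$. The section $\cC\cap\{h=1\}$ is stable under adding positive multiples of $x$, and it contains no line. It is therefore the epigraph $\{z\ge\Phi(u)\}$ of a finite convex function $\Phi$.

If $\Phi$ is differentiable at $v$, then up to a positive factor the only supporting functional at $y_v=(1,v,\Phi(v))$ is
\[
f_v(h,u,z)=z-\Phi(v)h-\nabla\Phi(v)\cdot(u-hv).
\]
Thus $f_v$ is a positive multiple of a wave.

\textbf{Step 3: a curvature bound.} Let $v,v'$ be points of differentiability, and put $\Delta=\nabla\Phi(v)-\nabla\Phi(v')$. Apply \eqref{eq:ptolemy} with
\[
\ell=f_v,\qquad f=f_{v'},\qquad y=y_{v'},\qquad\tilde x=(\Gamma(te),te,1),
\]
where $e$ is any vector and $t\to0$. Then $F=1+t\,e\cdot\Delta+O(t^2)$ and $H=t^2P_2(e)f_v(y_{v'})+O(t^3)$. Hence
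\[
(e\cdot\Delta)^2\le4P_2(e)f_v(y_{v'}).
\]
This argument needs $f_v(y_{v'})>0$. If instead $f_v(y_{v'})=0$, then $\Delta=0$ and the inequality is trivial. Exchange $v$ and $v'$ and add. Since $f_v(y_{v'})+f_{v'}(y_v)=\Delta\cdot(v-v')$, we get
\begin{equation}\label{eq:coco}
(e\cdot\Delta)^2\le2P_2(e)\,\Delta\cdot(v-v').
\end{equation}

If $P_2(e)=0$ for some $e\ne0$, then $e\cdot\nabla\Phi$ is almost everywhere constant, and the epigraph of $\Phi$ contains a line. This is impossible, so we may choose the coordinates $u$ with $P_2(u)=|u|^2$. Taking $e=v-v'$ in \eqref{eq:coco} gives $\Delta\cdot(v-v')\le2|v-v'|^2$. Thus the locally Lipschitz function
\[
\Psi(u)=|u|^2-\Phi(u)
\]
has a monotone gradient on a set of full measure, and is convex.

\textbf{Step 4: rigidity.} As $p\to0$ along a ray, $p/\Gamma(p)$ tends continuously to infinity along the same ray. So every large $u$ has the form $u=p/\Gamma(p)$ with $p$ small. Since $(\Gamma(p),p,1)\in\del\cC$, we have $\Phi(u)=1/\Gamma(p)$. Hence
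\[
\Psi(u)=\frac{|p|^2-\Gamma(p)}{\Gamma(p)^2}=-\frac{P_3(p)}{\Gamma(p)|p|^2}+O(1)=-\frac{P_3(u)}{|u|^2}+O(1).
\]
The leading term is odd. So the convex function $\Psi(u)+\Psi(-u)$ is bounded, and therefore constant. It follows that $\Psi$ is also concave, hence affine.

After a linear change of the coordinate $z$ we have $\Phi(u)=|u|^2$. As $\cC$ is the closure of $\cC\cap\{h>0\}$, it is the circular cone $\{hz\ge|u|^2,\ h\ge0,\ z\ge0\}$. The set $S$ is its section by $\{m=1\}$, where $m$ is a nonzero functional that is nonnegative on $\cC$. Such a section is an ellipsoid if $m>0$ on $\cC\setminus\{0\}$, and an elliptic paraboloid otherwise. So $V$ is round, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:amp}]
Let $Z_*=Z'+Z''$ be the split of Lemma~\ref{lem:gain}. To each of $Z',Z''$ that is not inert, apply Lemma~\ref{lem:transfer} with target $Z_*$ and a small $\eps$. Every move creates an inert leaf, so the tree has at least one.
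\end{proof}

\section{Proofs of Theorems \ref{thm:nonunique} and \ref{thm:response}}\label{app:neg}

Apply a map $(q,w)\mapsto\kappa(q,w+cq)$ to the whole tree of Proposition~\ref{prop:amp}, so that $q_*=(1,a_*)$ and $w_*=(0,b)$. Then $b\ne0$ and $\pi(q_*+sw_*)=a_*+sb$. A leaf $\kappa_i(q_*,\lambda_iw_*+c_iq_*)$ represents the curve
\[
a_*+\psi_i(s)b,\qquad\psi_i(s)=\frac{\lambda_is}{1+c_is}.
\]
Next multiply all second components in the tree by a small number. This leaves the $\lambda_i$ unchanged and shrinks $b$ and the $c_i$. We may therefore assume that:
\begin{itemize}
\item $q+sw\in\cC^\circ$ for every node $(q,w)$ and every $s\in[-1,1]$;
\item for some $\lambda<1$, each $\psi_i$ is holomorphic on the complex disc $|s|\le2$ and satisfies $|\psi_i(s)|\le\lambda|s|$ there.
\end{itemize}
By Cauchy's estimates, any composition $\psi$ of $k$ of the maps $\psi_i$ satisfies
\begin{equation}\label{eq:cauchy}
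|\psi^{(r)}(s)|\le2\,r!\,\lambda^k,\qquad s\in[-1,1],\ r\ge0 .
\end{equation}
Let $K\subset S^\circ$ be the convex hull of all the matrices $\pi(q+sw)$ above. It is compact. The inert leaves represent constant curves, and we let $K_0$ be the finite set of their values.

\subsection{Realizing Splits by Layers}

Fix a compact $\Theta\subset\R^n$. A \emph{family} is a Borel map $a:\Theta\times[0,1]\times\R^d\to K$ that is continuous in $\theta$ for each $(t,x)$. Let $\cM(a)$ be the set of pairs $(\theta,P)$ such that $P$ is the law of a driftless weak solution for $a_\theta$ started at the origin. We do not assume uniqueness. Laws on $C([0,1],\R^d)$ carry the weak topology.

\begin{lemma}\label{lem:usc}
Let $a$ and $a^j$, $j\ge1$, be families that satisfy one of the following conditions.
\begin{enumerate}
\item[(i)] $\sup_\theta|a^j_\theta-a_\theta|\to0$ almost everywhere.
\item[(ii)] There is an open set $O\subset(0,1)\times\R^d$ outside which $a^j=a$. On $O$, the family $a$ equals a matrix $\bar a_\theta$ independent of $(t,x)$, and $a^j_\theta=A_\theta(j\xi\cdot x)$ or $a^j_\theta=A_\theta(jt)$. Here $A_\theta$ is $1$-periodic and, with $\ell=\ell_\xi$ or $\ell=\ell_0$ respectively,
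\begin{equation}\label{eq:mean}
\int_0^1\frac{A_\theta(y)-\bar a_\theta}{\ell(1,A_\theta(y))}\,dy=0 .
\end{equation}
\end{enumerate}
Then any sequence $(\theta_j,P_j)\in\cM(a^j)$ is relatively compact, and its limit points lie in $\cM(a)$. In particular, any open set that contains $\cM(a)$ contains $\cM(a^j)$ for all large $j$.
\end{lemma}

\begin{proof}
The laws are tight because $K$ is bounded. Suppose that $(\theta_j,P_j)\to(\theta,P)$ along a subsequence. Fix $F\in C_c^\infty(\R^d)$ and $t_1<t_2$. We claim that
\begin{equation}\label{eq:avg}
E_{P_j}\Big|\int_{t_1}^{t_2}\big((a^j_{\theta_j}-a_\theta):\nabla^2F\big)(t,X(t))\,dt\Big|\to0 .
\end{equation}
By Krylov's estimate and dominated convergence, we may replace $a_\theta$ by $a_{\theta_j}$. The same argument then settles case (i).

In case (ii) the integrand now vanishes outside $O$. By Krylov's estimate we may replace $1_O1_{(t_1,t_2)}\nabla^2F$ by a matrix-valued $\Phi\in C_c^\infty(O)$ that is close to it in $L^{d+1}$. For layers in space, \eqref{eq:mean} provides a periodic matrix-valued $\chi_j$, bounded in $W^{2,\infty}$ uniformly in $j$, with
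\[
\chi_j''=\frac{A_{\theta_j}-\bar a_{\theta_j}}{\xi^\top A_{\theta_j}\xi}.
\]
Put $U_j=j^{-2}\,\Phi:\chi_j(j\xi\cdot x)$. For layers in time, take $\chi_j'=A_{\theta_j}-\bar a_{\theta_j}$ and $U_j=j^{-1}\,\Phi:\chi_j(jt)$. In both cases $|U_j|+|\nabla U_j|=O(1/j)$ and, almost everywhere,
\[
(\del_t+a^j_{\theta_j}:\nabla^2)U_j=\Phi:(a^j_{\theta_j}-a_{\theta_j})+O(1/j).
\]
It\^o's formula (F1) for $U_j$ proves \eqref{eq:avg}.

Let $Y$ be a bounded continuous functional of the path up to time $t_1$. By \eqref{eq:avg},
\[
E_{P_j}\Big[Y\Big(F(X(t_2))-F(X(t_1))-\int_{t_1}^{t_2}(a_\theta:\nabla^2F)(t,X(t))\,dt\Big)\Big]\to0 .
\]
Krylov's estimate holds uniformly for the $P_j$. It passes to $P$, first for continuous and then for Borel functions. Approximating $a_\theta:\nabla^2F$ in $L^{d+1}$ by continuous compactly supported functions, we find that the same expectation under $P$ is zero. Thus $(\theta,P)\in\cM(a)$. The last assertion follows by compactness.
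\end{proof}

Consider a split $Z=Z'+Z''$ of the tree, with wave $\ell$, and let $|s|\le1$. Write $q'+sw'=m'(1,a')$ and $q''+sw''=m''(1,a'')$. Then $\bar a=\pi(q+sw)$ equals $(m'a'+m''a'')/(m'+m'')$. By \eqref{eq:split}, the fraction
\[
p=\frac{\ell(q'+sw')}{\ell(q+sw)}=\frac{\ell(q')}{\ell(q)}\in(0,1)
\]
\emph{does not depend on $s$}. Let $A=a'$ on $(0,p)$ and $A=a''$ on $(p,1)$. The integral in \eqref{eq:mean} is
\[
\frac{m'(a'-\bar a)+m''(a''-\bar a)}{\ell(q+sw)}=0 .
\]
So a single arrangement of layers realizes the split for all $s$ simultaneously.

\begin{lemma}\label{lem:refine}
Let $s:\Theta\to[-1,1]$ be continuous and let $U=(t',t'')\times\R^d$. Let $a^0$ be a family equal to $a_*+s(\theta)b$ on $U$, and let $G\supset\cM(a^0)$ be open. There are families $a^k$, $k\ge1$, equal to $a^0$ outside $U$, such that $\cM(a^k)\subset G$ and the following holds. For each $k$, the set $U$ is the disjoint union of a null set, on which $a^k=a_*$, and finitely many open sets. Each open set is of one of two kinds:
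\begin{itemize}
\item \emph{frozen}: $a^k$ equals a fixed element of $K_0$ there;
\item \emph{active}: $a^k_\theta=a_*+\psi(s(\theta))b$ there, with $\psi$ a composition of $k$ of the maps $\psi_i$.
\end{itemize}
The family $a^{k+1}$ differs from $a^k$ only on the active sets of $a^k$.
\end{lemma}

\begin{proof}
For $k=0$, regard $U$ as active. On an active set, $a_\theta^k$ is the curve of the root evaluated at $\psi(s(\theta))\in[-1,1]$. Replace it by layers that realize the first split of the tree. This divides the set into two open sets and a null set of interfaces, on which we put $a_*$. By Lemma~\ref{lem:usc}(ii), the solution set stays inside $G$ if the frequency $j$ is large enough.

Continue down the tree one split at a time, choosing each frequency after the previous ones. Do this for each active set in turn. After finitely many steps we reach $a^{k+1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nonunique}}

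Take $\Theta=[-1,1]$, $s(\theta)=\theta$ and $U=(0,1)\times\R^d$. Let $a^0_\theta=a_*+\theta b$ on $U$, and $a^0=a_*$ at times $0$ and $1$. The only solution for $a^0_\theta$ is the law $W_\theta$ of $\sqrt{2(a_*+\theta b)}\,B$. Apply Lemma~\ref{lem:refine} with
\[
G=\{(\theta,P):\mathrm{dist}(P,W_\theta)<\eps\}.
\]
At a point that is active for every $k$, \eqref{eq:cauchy} shows that $a^k_\theta\to a_*$ uniformly in $\theta$. At any other point, $a^k_\theta$ is eventually independent of both $k$ and $\theta$. Hence $a^k_\theta$ converges pointwise, u$\!$niformly in $\theta$, to a Borel function $a$ with values in $K_0\cup\{a_*\}$. This limit does not depend on $\theta$.

Fix $\theta$. By (F1) there are laws $P_k$ with $(\theta,P_k)\in\cM(a^k)\subset G$. By Lemma~\ref{lem:usc}(i), a limit point of $(P_k)$ is a solution for $a$, and it lies within $\eps$ of $W_\theta$.

If $S$ is bounded, all waves are spatial. Then $a$ does not depend on $t\in(0,1)$, and its values at times $0$ and $1$ are immaterial. \qed

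\subsection{Proof of Theorem \ref{thm:response}}

Changing the sign of all second components in the tree if necessary, choose $\xi$ with $\xi^\top b\xi=1$. Put
\[
\gamma=\xi^\top a_*\xi,\qquad g(x)=\cos(\xi\cdot x),\qquad J=[e^{-\gamma-1/2},e^{-\gamma+1/2}].
\]
Running the constant coefficient $a_*+sb$ for a time $h$ multiplies $Eg(X)$ by $e^{-h(\gamma+s)}$.

Let $t_k=1-2^{-k}$. We construct $a$ on the intervals $[t_k,t_{k+1}]$ in turn. It will be $C_b^\infty$ on each of them and equal to $a_*$ near their endpoints. Once $a$ is defined up to time $t_k$, the function $Y_k(\theta)=Eg(X_\theta(t_k))$ is continuous. We maintain the condition
\begin{equation}\label{eq:inv}
Y_k>0\quad\text{and}\quad|s_k|<1\quad\text{on }\Theta,\qquad\text{where }s_k=2^k\log(Y_k/\phi)-\gamma .
\end{equation}
It holds for $k=0$, because $Y_0=1$ and $\phi$ takes values in $J$.

Assume \eqref{eq:inv} for $k$. Choose $\tilde s\in C_c^\infty(\R^n)$ with $|\tilde s|\le1$, so close to $s_k$ on $\Theta$ that $|2s_k-\tilde s|<1$ there. Provisionally use the coefficient $a_*+\tilde s(\theta)b$ on $U=(t_k,t_{k+1})\times\R^d$, and $a_*$ afterwards. This family has unique solutions, and it gives $s_{k+1}=2s_k-\tilde s$. Its solution set therefore lies in the open set
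\[
G=\Big\{(\theta,P):\ E_Pg(X(t_{k+1}))>0,\ \ \Big|2^{k+1}\log\frac{E_Pg(X(t_{k+1}))}{\phi(\theta)}-\gamma\Big|<1\Big\}.
\]

Apply Lemma~\ref{lem:refine}. Its formulas define the refined families for all $\theta\in\R^n$. By \eqref{eq:cauchy} and the chain rule, enough refinements give a family $\tilde a$ whose $\theta$-derivatives of orders $1,\dots,k+1$ have norm at most $\eps$ on $U$.

Now smooth it. On $U$, replace $\tilde a$ by
\[
a_*+\zeta_j(t)\;\eta_j*\big[(\tilde a-a_*)1_U\big].
\]
Here $\eta_j$ is a standard mollifier in $(t,x)$, and the cutoffs $\zeta_j\in C_c^\infty(t_k,t_{k+1})$ satisfy $0\le\zeta_j\uparrow1$. These functions are $C_b^\infty$, take values in the convex set $K$, and obey the same bounds on their $\theta$-derivatives. They converge to $\tilde a$, uniformly in $\theta$, at every point of the frozen and active sets. By Lemma~\ref{lem:usc}(i), the solution set lies in $G$ for large $j$. Fixing such a $j$ defines $a$ on $[t_k,t_{k+1}]$ and proves \eqref{eq:inv} for $k+1$.

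Finally set $a=a_*$ at time $1$. Parts 1 and 2 hold by construction. The unique strong solution on $[0,1)$ extends continuously to time $1$ because $a$ is bounded. By \eqref{eq:inv} and bounded convergence,
\[
v_\theta(0,0)=\lim_{k\to\infty}Y_k(\theta)=\phi(\theta),
\]
which is part 3.

If instead we stop at time $t_k$ and use $a_*$ afterwards, the family is $C_b^\infty$ up to time $1$. Its value is $\phi\exp(2^{-k}s_k)$, which is within $\eps$ of $\phi$ for large $k$. \qed

\subsection{Proof of Corollary \ref{cor:plane}}\label{app:three}

Only the reduction to three values remains. Let $V$ be the class of diagonal $2\times2$ matrices. For small $\eta$ and large $R$, the finite set $K_0$ lies in the convex hull of the three stated matrices $A_1,A_2,A_3$. An inert leaf $(q,cq)$ then has $q=\sum_it_i(1,A_i)$ with $t_i\ge0$. Separating the nonzero terms one at a time, each with second component $c$ times its first, satisfies \eqref{eq:split}. After enlarging the tree and $K$, we may thus assume that $K_0\subset\{A_1,A_2,A_3\}$.

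When an open set $O$ is layered with fraction $p$, the measure of the first phase in $[0,1]\times B_i$ tends to $p$ times the measure of $O$ there as the frequency grows. The same holds for the second phase, with $1-p$. In the $k$th refinement of Lemma~\ref{lem:refine}, take all frequencies so large that each phase receives at least half of this limit, for every $i\le k$.

The tree has an inert leaf. So from the $i$th refinement on, each refinement freezes a fixed positive fraction of the active part of $[0,1]\times B_i$. The points that stay active forever therefore form a null set. Hence the coefficient $a$ in the proof of Theorem~\ref{thm:nonunique} lies in $\{A_1,A_2,A_3\}$ almost everywhere. By Krylov's estimate, setting it equal to $A_1$ on the exceptional set does not change its weak solutions. \qed

\end{document}
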